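# Once-reinforced random walk is transient and diffusive in dimensions four and higher for weak reinforcement

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that once-reinforced random walk on $\mathbb Z^d$ with small reinforcement is transient and converges to Brownian motion for every $d\ge4$. This was known for $d\ge 6$. It settles the transient half of the Beffara–Sidoravicius conjecture in dimensions four and five. We also obtain a Green function bound of the same order as for simple random walk. The proof covers all edge and site reinforcements of small total variation.

## 1. Introduction

Let $w,\tilde w:\{0,1,\dots\}\to(0,\infty)$ satisfy
$$w(0)=\tilde w(0)=1,\qquad \sum_k|w(k+1)-w(k)|\le a,\qquad \sum_k|\tilde w(k+1)-\tilde w(k)|\le a. \tag{1}$$
For a nearest-neighbour path $X$ in $\mathbb Z^d$, let $\ell_t(y)=\#\{s\le t:X_s=y\}$. Let $e_t(x,y)$ be the number of crossings of the undirected edge $\{x,y\}$ by time $t$. We study the walk with $X_0=0$ and
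$$\mathbb P(X_{t+1}=y\mid X_0,\dots,X_t)\ \propto\ w(e_t(X_t,y))\,\tilde w(\ell_t(y)),\qquad y\sim X_t. \tag{2}$$
Taking $\tilde w\equiv1$ and $w(k)=1+a$ for $k\ge1$ gives Davis's *once-reinforced random walk* (ORRW) [D]. Exchanging $w$ and $\tilde w$ gives Sapozhnikov's self-attracting walk [S].

**Previous results.** Beffara and Sidoravicius conjectured that for $d\ge3$ ORRW is transient for small $a$ and recurrent for large $a$ (see [K]). Elboim and Kozma [EK] proved transience and an invariance principle for small $a$ when $d\ge6$. Their capacity-to-volume estimate needs $d\ge6$, and they note that $d=5$ would require a different induction.

For $2\le d\le5$, neither recurrence nor transience was known for any $a>0$ (see the introduction of [BP]). In dimensions four and five the best bounds were those of Bou-Rabee and Peres [BP], who improved on Collevecchio and Tarrès [CT]. They show that the range at time $n$ has order at least $n^{d/(d+1)}$, and that $\mathbb E\ell_n(y)\le Cn^{1/(d+1)}$.

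**Theorem.** *For each $d\ge4$ there are $a_0>0$ and $K<\infty$ such that the following hold whenever (1) holds with $a\le a_0$.*

1. *$\mathbb E\,\ell_\infty(y)\le K(1+|y|)^{2-d}$ for all $y\in\mathbb Z^d$. In particular, almost surely every site is visited finitely often.*
2. *There is $\sigma>0$ such that $(n^{-1/2}X_{\lfloor nt\rfloor})_{t\ge0}$ converges in law, locally uniformly, to $\sigma$ times standard Brownian motion. Moreover $\mathbb E|X_n|^2/n\to d\sigma^2$.*

Both statements are new for ORRW in dimensions four and five. We do not treat $d=3$ or large reinforcement.

**Method and credit.** Parts of our argument resemble the transience proof for balanced excited walk by Benjamini, Kozma and Schapira [BKS], where reinforced walks appear only as motivation. They read their walk from independent walks, one moving at a time, on history-dependent clocks. They then take the worst case over the clocks and multiply probabilities.

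The resemblance appears twice. Lemma 2 multiplies worst-case probabilities over disjoint regions of space; in that form it is the "demon" argument of [EK]. Lemma 3 drives two reinforced walks, on different clocks, by one sequence of independent walks. Induction on scales through relaxed points and concatenation is due to Elboim and Sly [ES] and is used in [EK]. Tolerating boundedly many bad sub-boxes is standard in multiscale analysis.

There are two new ingredients.

* In $d=4$ the walk cannot avoid its past with probability bounded below. We let it hit its past, at a cost $1-O(a)$ per hit. There are only $O(\log n)$ hits, so a coupling attempt lasts $n$ steps with probability $n^{-O(a)}$.
* We replace the capacity estimate of [EK] by a compactness argument. A limit of occupation densities is superharmonic, and any point where control is lost, outside a finite set, is an atom of its Riesz measure. A single path has no net flux, so this measure vanishes.

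## 2. Conventions and two general lemmas

Fix $d\ge4$, assume $0<a\le1/100$, and set
$$\gamma=\frac1{400d},\quad \beta=\frac{\gamma}{12d},\quad J=\frac4\beta,\quad M=5J+2,\quad p=50d,\quad A=\frac{60d}\beta,\quad \eta=\frac1{500}.$$
Two further constants $H,K\ge1$ are chosen in Section 7, and $a_0$ is chosen last. **The constants $C,c$ and the meaning of "large" never depend on $H$, $K$, $a$ or the weights.** They depend only on $d$ unless indicated. We always assume $aKH\le c_0$, where $c_0=c_0(d)$ is fixed in Lemma 3.

We write $B(x,r)$ for the closed Euclidean ball, in $\mathbb R^d$ or $\mathbb Z^d$ according to context. A *dyadic* number is one of $2,4,8,\dots$. Let $m(r)$ and $u(r)$ be the largest dyadic numbers not exceeding $r^{1.6}$ and $r^{0.99}$ respectively. Put $\rho(m)=m^{0.55}$, $R_t=\{X_0,\dots,X_t\}$ and $X_n^*=\max_{j\le n}|X_j|$.

The *fresh walk* is the walk (2) started at $0$ with no history. For $\Lambda\subset\mathbb Z^d$, a *$\Lambda$-walk* is any random nearest-neighbour path, with any starting point, that obeys (2) whenever $X_t\in\Lambda$. Its other steps are arbitrary.

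The first lemma is a version of the volume exhaustion argument in [EK].

**Lemma 1.** *Let $s\ge1$. Given any past, a walk obeying (2) stays in a given ball of radius $s$ for more than $kCs^{4d}$ further steps with probability at most $2^{-k}$, for each integer $k\ge1$.*

*Proof.* Freeze the weights at time $t$. This gives a reversible chain with conductances $w(e_t(x,y))\tilde w(\ell_t(x))\tilde w(\ell_t(y))\in[\frac12,2]$. Let $P_t$ be its transition matrix restricted to the ball. Let $h_t=(I-P_t)^{-1}1$ be its mean exit time, extended by zero outside the ball.

The commute time identity gives $\|h_t\|_\infty\le Cs^{d+1}$. Since $h_{t+1}-h_t=(I-P_{t+1})^{-1}(P_{t+1}-P_t)h_t$,
$$\|h_{t+1}-h_t\|_\infty\le Cs^{2d+2}\|P_{t+1}-P_t\|_{\infty\to\infty}.$$
By (1), the sum of these quantities over $t$ is at most $Cs^{3d+2}$. Before the exit, the conditional mean of $h_t(X_{t+1})$ is $h_t(X_t)-1$. Telescoping bounds the mean exit time by $Cs^{3d+2}\le Cs^{4d}$. Now iterate Markov's inequality. ∎

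**Lemma 2.** *Let $\Lambda_1,\dots,\Lambda_k$ be disjoint. Let each $E_i$ be a union of cylinder events, with probability at most $q_i$ for every $\Lambda_i$-walk. Then every $\bigcup_i\Lambda_i$-walk satisfies $\mathbb P(\bigcap_iE_i)\le\prod_iq_i$.*

*Proof.* For a finite path $\pi$, let $V_i(\pi)$ be the supremum of $\mathbb P(E_i)$ over random continuations of $\pi$ that obey (2) in $\Lambda_i$. If $\pi$ ends outside $\Lambda_i$, no step increases $V_i$, because every step is allowed. If $\pi$ ends in $\Lambda_i$, a step with law (2) does not increase $V_i$ in mean, as one sees by choosing a nearly optimal continuation after each possible step.

The walk is in at most one $\Lambda_i$ at a time, so $\prod_iV_i(X_0,\dots,X_t)$ is a supermartingale. It starts at most at $\prod_iq_i$, and on $\bigcap_iE_i$ it eventually equals $1$. ∎

## 3. Coupling with a fresh walk

A site $z$ is **$s$-relaxed** at time $t$ if
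$$\sum_{y\in R_t\cap B(z,s)}(1+|y-z|)^{-2}\le H\log s .$$
It is **$m$-regular** at time $t$ if every nearest-neighbour path from $z$ to the complement of $B(z,m^\gamma)$ contains a $\rho(m)$-relaxed site. A set is $m$-regular if all its sites are. If either property holds at time $t$, it holds at all earlier times.

Let $C_2=1+\sup_n n^{-1/2}\|S_n^*\|_p$, where $S$ is simple random walk. For dyadic $n$, let $\mathbf I(n)$ be the following statements about the fresh walk.

* **(I1)** $\frac12\le n^{-1/2}\|X_n\|_2\le2$.
* **(I2)** $\|X_n^*\|_p\le C_2n^{0.51}$.
* **(I3)** $\mathbb E\ell_n(y)\le K(1+|y|)^{2-d}$ for all $y$.
* **(I4)** With probability at least $1-n^{-p}$, all of $\mathbb Z^d$ is $n$-regular at time $\lfloor n^{1.1}\rfloor$.

By lattice symmetry, $X_n$ has mean zero and covariance $n\sigma_n^2\,\mathrm{Id}$ for some $\sigma_n\ge0$. Under (I1), $c\le\sigma_n\le C$. For large $n$, (I2) gives
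$$\mathbb P(X_n^*>\rho(n)/2)\le n^{-d}. \tag{3}$$

**Lemma 3.** *Let $m$ be large and assume $\mathbf I(m)$. Let $X$ continue an arbitrary path $X_0,\dots,X_t$ according to (2). Then $X$ can be coupled with a fresh walk $Y$ so that, outside an event of probability $2m^{-p}$, the following holds for all $j\le m$: if $\{X_t,\dots,X_{t+j}\}$ is $m$-regular at time $t+j$, then*
$$|X_{t+j}-X_t-Y_j|\le m^{0.1}.$$

*Proof.* Put $\rho=\rho(m)$ and $k=\lceil m^{0.02}\rceil$. We build $X$ and $Y$ in rounds, each with two phases.

*Waiting phase.* Run $X$ alone until it stands at a site that is $\rho$-relaxed for its own current range, but for at most $k$ steps. Then do the same for $Y$.

*Joint phase.* Let $R^X$ be the set of sites within distance $1$ of the range of $X$ at the start of this phase. Define $R^Y$ likewise. Start a new independent fresh walk $W$.

Suppose $X$ has copied every increment of $W$ so far. Let $P$ and $Q$ be the laws prescribed by (2) for the next increments of $X$ and $W$. If $X$ is outside $R^X$, then $P=Q$, and $X$ copies $W$. If $X$ is in $R^X$, we still have
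$$P\ge\Big(\frac{1-a}{1+a}\Big)^4Q\ge(1-8a)Q.$$
In that case $X$ copies $W$ with probability $1-8a$. Otherwise it *breaks*, and steps with law $(P-(1-8a)Q)/(8a)$. Treat $Y$ in the same way, with independent coins. The round ends after the first step at which either walk breaks. Both walks have the correct laws.

Suppose both walks begin a joint phase at $\rho$-relaxed sites $z,z'$. The probability of no break in its first $m$ steps is $\mathbb E(1-8a)^N$, where
$$N=\sum_{i<m}\big(1\{z+W_i\in R^X\}+1\{z'+W_i\in R^Y\}\big).$$
As $d\ge4$, (I3) and the definition of a relaxed site give $\mathbb E[N;W_m^*\le\rho/2]\le CKH\log m$. By (3) and Markov's inequality, $N\le C'KH\log m$ with probability at least $\frac12$. If $c_0$ is small enough, it follows that
$$\mathbb E(1-8a)^N\ge\tfrac12m^{-0.01}. \tag{4}$$

We exclude three events.

* (a) In one of the first $k$ rounds, a walk waits $k$ steps without leaving the ball of radius $m^\gamma$ around the site where that wait began.
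* (b) In each of the first $k$ rounds, the joint phase begins with both walks at relaxed sites and ends within $m$ steps.
* (c) Some site is not $m$-regular for $Y$ at its time $\lfloor m^{1.1}\rfloor$.

Since $m^{4d\gamma}=m^{0.01}$, Lemma 1 and (4) show that (a) and (b) each have probability at most $e^{-cm^{0.01}}$. By (I4), (c) has probability at most $m^{-p}$.

Take $j$ as in the statement, and consider the first moment at which $X$ has made $j$ new steps. Suppose $k$ rounds have been completed by then. In those rounds $Y$ made at most $m+k^2\le m^{1.1}$ steps, so each wait began at a site that was still regular when the wait ended.

If such a wait ended at a site that is not relaxed, it lasted $k$ steps, and since (a) fails it left the ball of radius $m^\gamma$. By regularity it passed a relaxed site, where it would have stopped. Hence all these waits ended at relaxed sites. Their joint phases lasted at most $j\le m$ steps, so (b) occurs, a contradiction.

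Thus fewer than $k$ rounds have been completed. Each walk has therefore made at most $k(k+1)$ steps not shared with the other. Their clocks differ by at most $k(k+1)$, and their displacements by at most $2k(k+1)$. Hence $|X_{t+j}-X_t-Y_j|\le3k(k+1)\le m^{0.1}$. ∎

**Corollary 4.** *Let $m$ be large, assume $\mathbf I(m)$, and let $km\le m^{1.1}$. The fresh walk can be coupled with a concatenation $Z$ of $k$ independent fresh walks of length $m$ so that*
$$\Big\|\max_{j\le km}|X_j-Z_j|\Big\|_p\le Ckm^{0.1}.$$

*Proof.* Apply Lemma 3 successively at times $0,m,2m,\dots$, keeping $m$ steps of each walk. Each new $Y$ has the fresh law given everything before it, so these copies are independent. By (I4), the error in one block exceeds $m^{0.1}$ with probability at most $3m^{-p}$. It never exceeds $2m$. ∎

## 4. Barriers

In this section $r$ is large, $m=m(r)$, $\rho=\rho(m)\le r^{0.88}$, and $\mathbf I(m)$ is assumed. A *block* started at time $t$ from $y=X_t$ ends at the time $\tau$ when the walk leaves $B(y,\rho)$, or at $\tau=t+m$ if that comes first.

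Call a pair $(g,\kappa)$ **admissible at $y$** if $g\in C^3(B(y,2\rho))$, $g(y)>0$, $|\kappa|\le r^{-1.98}$, and
$$\sup_{B(y,2\rho)}|\nabla^ig|\le r^{-0.99i}g(y)\quad(i=1,2,3),\qquad \frac{\sigma_m^2\,\Delta g(y)}{2g(y)}+\kappa\le-r^{-2.05}. \tag{5}$$

**Lemma 5.** *Let $X$ be a $\Lambda$-walk, let $B(y,\rho)\subset\Lambda$, and let $(g,\kappa)$ be admissible at $y$. Given any past with $X_t=y$,*
$$\mathbb E\big[g(X_\tau)e^{\kappa(\tau-t)};\ B(y,2\rho)\text{ is $m$-regular at time }\tau\big]\le g(y).$$

*Proof.* Normalize $g(y)=1$. Then $g$ and $e^{\kappa(\tau-t)}$ take values in $[\frac12,2]$. Up to time $\tau$ the walk obeys (2), so Lemma 3 applies.

By that lemma and (3), outside an event of probability $Cm^{-4}$, regularity at time $\tau$ forces $|X_\tau-y|\le\rho/2+m^{0.1}<\rho$. Then $\tau=t+m$ and $|X_\tau-y-Y_m|\le m^{0.1}$. So the expectation is at most
$$e^{\kappa m}\Big(\mathbb E[g(y+Y_m);|Y_m|\le\rho]+r^{-0.99}m^{0.1}+Cm^{-4}\Big).$$
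By Taylor's formula and (3), the expectation in this expression is at most
$$1+\tfrac12m\sigma_m^2\Delta g(y)+Cr^{-2.97}\rho m+Cm^{-2}.$$
The error terms sum to at most $mr^{-2.06}$. Now use $1+x\le e^x$ and (5). ∎

For $S\subset\mathbb Z^d$, let $S^+$ be its $2\rho$-neighbourhood.

**Lemma 6.** *Let $X$ be a $\Lambda$-walk and let $S^+\subset\Lambda$. Let $h:\mathbb Z^d\to[1,h_{\max}]$ and $V:\mathbb Z^d\to[-r^{-1.98},r^{-1.98}]$ satisfy the following.*

* *If $y\notin S$, then $V(y)\le0$, and $h(z)\le h(y)$ for all $z\sim y$.*
* *If $y\in S$, there is $g\ge h$ on $B(y,2\rho)$, with $g(y)=h(y)$, such that $(g,\max_{B(y,\rho)}V)$ is admissible at $y$.*

*Then, with probability at least $1-e^{-\lambda}$, at every time $t$ at which $S^+$ is $m$-regular,*
$$\sum_y\ell_t(y)V(y)\le\lambda+\log h_{\max}+1.$$

*Proof.* Put $t_0=0$. If $X_{t_k}\in S$, let $t_{k+1}$ be the end of the block started at $t_k$. Otherwise let $t_{k+1}=t_k+1$. By Lemma 5,
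$$h(X_{t_k})\exp\Big(\sum_{s<t_k}V(X_s)\Big)\,1\{S^+\text{ is $m$-regular at time }t_k\}$$
is a nonnegative supermartingale. With probability at least $1-e^{-\lambda}$ it never exceeds $h_{\max}e^\lambda$. If $t_k\le t<t_{k+1}$, regularity at $t$ implies regularity at $t_k$. The times from $t_k$ to $t$ contribute at most $mr^{-1.98}\le1$ to the sum. ∎

## 5. A compactness argument

Fix $x\in\mathbb Z^d$ and a dyadic $r$. In this section "rescaled" refers to the map $y\mapsto(y-x)/r$.

Given $\ell:\mathbb Z^d\to[0,\infty)$, let $\nu$ be the rescaled image of the measure $\ell/(r^2\log^3r)$. Given $G\subset\mathbb Z^d$ and $O\subset\mathbb R^d$, write $O\sqsubset G$ if every site whose rescaled image is in $O$ belongs to $G$. Let $\mathbb B$ be the open ball of radius $9M$ about $0$.

We define a countable family of **tests** on the pair $(\ell,G)$. A *rational ball* has rational centre and radius.

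* **(T1)** For rational $z,s$ with $B(z,3Ms)\subset\mathbb B$: if $B(z,3Ms)\sqsubset G$, then
$$\nu(B(z,2Ms))\le C_{z,s}\big(1+\nu(B(z,s))\big).$$
The constants $C_{z,s}$ come from the next proof.
* **(T2)** For each finite union $O$ of open rational balls with $\overline O\subset\mathbb B$, fix a countable $C^2$-dense subset of $\{\psi\in C_c^\infty(\mathbb B):\operatorname{supp}\nabla\psi\subset O\}$. For $\psi$ in this subset and an integer $k\ge1$: if $O\sqsubset G$, then
$$\Big|\int\Delta\psi\,d\nu\Big|\le\frac{1+\nu(O)}k.$$

**Lemma 7.** *Fix a test. Let $r$ be large, depending on the test, and assume $\mathbf I(m(r))$. For a $B(x,20Mr)$-walk, let $G_t$ be the set of $m(r)$-regular sites at time $t$. With probability at least $1-2e^{-\log^2r}$, the pair $(\ell_t,G_t)$ passes the test at all times.*

*Proof.* We apply Lemma 6 with $\lambda=\log^2r$, describing all functions in rescaled coordinates. Constants may depend on the test.

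For (T1), take $S=B(z,2Ms)$ and
$$g(y)=2+e^{-16dM^2}-e^{-4d|y-z|^2/s^2},\qquad h=\min(g,2),\qquad V=r^{-2}\big(c1_S-C1_{B(z,s)}\big).$$
On $S$ we have $h=g$, and off $S$ the function $h$ equals its maximum. Also $\Delta g$ is negative and bounded away from $0$ on $S\setminus B(z,s/2)$. So the hypotheses of Lemma 6 hold for small $c$ and large $C$. Its conclusion gives (T1).

For (T2), let $S\subset O$ be a compact neighbourhood of $\operatorname{supp}\nabla\psi$. For a small fixed $\varepsilon>0$, take
$$g=h=2\pm\varepsilon\psi,\qquad V=r^{-2}\big(\mp\tfrac14\sigma_m^2\varepsilon\Delta\psi-C\varepsilon^21_O\big).$$
Since $\Delta g/(2g)=\pm\frac14\varepsilon\Delta\psi+O(\varepsilon^2)$, the hypotheses hold for large $r$, with $C$ independent of $\varepsilon$. The two signs give $|\int\Delta\psi\,d\nu|\le C'\varepsilon\nu(O)+C'/(\varepsilon\log r)$. Choose $\varepsilon$ small and then $r$ large. ∎

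Call a pair $(z,v)$, with $z\in\mathbb Z^d$ and $v$ dyadic, **light** for $\ell$ if
$$\ell(B(y,v))\le v^2\log^3v\quad\text{for some site }y\in B(z,Mv).$$
Only one such $y$ is required, so a few small regions of huge local time do not destroy lightness.

Consider the following property of $(\ell,G)$.

> **(P)** For each dyadic $u\in[r^{0.98},r/8]$ there is a set $F_u$ of at most $J$ sites in $B(x,10Mr)$ such that the following holds. If $z\in B(x,9Mr)$, $\operatorname{dist}(z,F_u)\ge50Mu$, $v\in[r^{0.98},u]$ and $(z,v)$ is light, then $B(z,5Mv)\subset G$.

The next statement is deterministic.

**Proposition 8.** *There are a number $\theta\in\{2^{-2},2^{-3},\dots\}$ and a finite family of tests, both depending only on $d$, with the following property. Let $r$ be large, let $(\ell,G)$ satisfy (P) and pass these tests, and let $(x,r)$ be light. Then:*

* **(W1)** *$(z,v)$ is light for all $z\in B(x,6Mr)$ and all dyadic $v\in[\theta^2r,\theta r]$.*
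* **(W2)** *For some integer $i\in[1,M]$, $\ \ell(\{y:ir\le|y-x|\le(i+1)r\})\le r^2\log^4r$.*

*Proof.* By Harnack's inequality there is $C_*$ with the following property. If $f\ge0$ is harmonic in $\{|y|<8M\}$ and $\int_{B(y_*,1/2)}f\le1$ for some $|y_*|\le M$, then $f\le C_*$ on $B(0,7M)$. Choose $\theta$ so that
$$C_*\operatorname{vol}B(0,2s)<s^2\qquad\text{for all }s\le\theta. \tag{6}$$

Enumerate the tests. If the proposition is false, then for each $j$ there is a counterexample $(\ell_j,G_j)$, at a scale $r_j\ge j$, that passes the first $j$ tests. We work in rescaled coordinates.

Pad the sets in (P) to $J$-tuples, and pass to a subsequence along which the following hold.

* For each rational ball $D$, open or closed, $\nu_j(D)$ converges in $[0,\infty]$, and the truth of $D\sqsubset G_j$ is eventually constant.
* For each $s=2^{-i}\le\frac18$, the rescaled tuple $F_{sr_j}$ converges to a tuple $F^s$.
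* The points witnessing lightness converge to some $y_*\in B(0,M)$. Thus $\limsup_j\nu_j(B(y_*,\frac12))\le1$.

Let $F$ be a subsequential limit of $F^s$ as $s\to0$. It has at most $J$ points. Let $U$ be the union of the open rational balls $D$ such that $\overline D\subset\mathbb B\setminus F$, $D\sqsubset G_j$ eventually, and $\lim_j\nu_j(D)<\infty$. Passing to further subsequences does not change $U$.

*Step 1: a criterion for belonging to $U$.* We claim that for each compact $\mathcal K\subset\mathbb B\setminus F$ there is $s_0>0$ such that, for $y\in\mathcal K$ and $s=2^{-i}\le s_0$,
$$\limsup_j\nu_j(B(y,2s))<s^2\quad\Longrightarrow\quad B(y,Ms)\subset U. \tag{7}$$

Choose a power of two $s_0\le\frac18$ so that $\mathcal K$ is at distance more than $51Ms_0$ from $F^{s_0}\cup F\cup\partial\mathbb B$. Let $y_j$ be a site whose rescaled image is nearest to $y$. Since $\log(sr_j)/\log r_j\to1$, the hypothesis of (7) makes $(y_j,sr_j)$ light for large $j$.

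Property (P), with $u=s_0r_j$, then gives $B(y,4Ms)\sqsubset G_j$. Test (T1), at a rational $z$ within $s/2$ of $y$, shows that $\nu_j(B(z,2Ms))$ is bounded. This proves (7).

It follows that $U\ne\emptyset$. Indeed, take a closed ball $\mathcal K\subset B(y_*,\frac12)\setminus F$. For small $s$ it contains at least $c_{\mathcal K}s^{-d}$ disjoint rational balls of radius $2s$. One of them has limiting mass at most $s^d/c_{\mathcal K}<s^2$.

*Step 2: the limit on $U$.* Pass to a subsequence so that $\nu_j$ converges vaguely on $U$ to a Radon measure $\nu$. By (T2) and density,
$$\int\Delta\psi\,d\nu=0\qquad\text{whenever }\psi\in C_c^\infty(\mathbb B)\text{ and }\operatorname{supp}\nabla\psi\subset U. \tag{8}$$
By Weyl's lemma, $\nu$ has a harmonic density $f\ge0$ on $U$.

*Step 3: blow-up off $U$.* Put $E=\mathbb B\setminus(U\cup F)$. Fix $z\in E$, and let $\mathcal K\subset\mathbb B\setminus F$ be a closed ball around $z$. For $y\in U$ close to $z$, let $\delta=\operatorname{dist}(y,U^c)\le|y-z|$, and choose a power of two $s\in(\delta/6,\delta/3]$.

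Then $B(y,2s)\subset U$ but $B(y,Ms)\not\subset U$. By (7) and the mean value property, $f(y)\operatorname{vol}B(0,2s)\ge s^2$. Hence
$$f(y)\ge c|y-z|^{2-d}\qquad\text{for all }y\in U\text{ near }z. \tag{9}$$

Set $f=+\infty$ on $E$. By (9), $f$ is continuous from $\mathbb B\setminus F$ to $[0,\infty]$. It has the local super-mean-value property, and it is finite on the nonempty set $U$. Since $\mathbb B\setminus F$ is connected, $f$ is superharmonic there.

We use two classical facts [AG]. A nonnegative superharmonic function extends superharmonically across an isolated point. Locally, a superharmonic function is the Newtonian potential of the Radon measure $\mu=-\Delta f\ge0$ plus a harmonic function.

By the first fact, $f$ extends to $\mathbb B$. By the second and dominated convergence, if $\mu(\{z\})=0$ then the average of $f$ over $B(z,s)$ is $o(s^{2-d})$ as $s\to0$. So (9) shows that every point of $E$ is an atom of $\mu$. In particular $E$ is countable.

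*Step 4: zero flux.* Some sphere about $0$ with radius in $(8M,9M)$ misses $E\cup F$, and so lies in the open set $U$. Take a radial $\psi\in C_c^\infty(\mathbb B)$ with $\psi\ge0$, $\psi=1$ on $B(0,8M)$ and $\operatorname{supp}\nabla\psi\subset U$. By (8),
$$\mu(B(0,8M))\le\int\psi\,d\mu=-\int f\Delta\psi=0.$$
Thus $B(0,8M)\setminus F\subset U$, and $f$ is harmonic in $\{|y|<8M\}$. Since $\int_{B(y_*,1/2)}f\le1$, the choice of $C_*$ gives
$$\limsup_j\nu_j(\mathcal K)\le C_*\operatorname{vol}\mathcal K\qquad\text{for every compact }\mathcal K\subset B(0,7M)\setminus F. \tag{10}$$

*Step 5: contradiction.* As $M>2J$, one of the closed shells in (W2) misses $F$. By (10), (W2) holds for large $j$.

So (W1) fails for all large $j$. Along a subsequence it fails at rescaled points converging to some $z\in B(0,6M)$, with a fixed ratio $s=v_j/r_j\in[\theta^2,\theta]$. Let $\mathbf e$ be a unit vector. One of the $J+1$ disjoint balls $B(z+5is\mathbf e,2s)$, $0\le i\le J$, misses $F$. By (10) and (6), the upper limit of its mass is less than $s^2$. Its centre is within $(M-2)s$ of $z$. So the pair in question is light for large $j$, a contradiction. ∎

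## 6. Failures are rare

From now on, lightness at time $t$ refers to $\ell_t$. Let $C_1=C_1(d)\ge1$ be the constant produced in Step 3 of the proof of Proposition 10. Consider two more properties of $(x,r)$ at time $t$.

* **(W3)** For some set $F$ of at most $J$ sites,
$$\sum_{\substack{y\in B(x,r^{1-\eta})\\ \operatorname{dist}(y,F)>r^{1-3\eta}}}\frac{\ell_t(y)}{|y-x|^2+r^{2-4\eta}}\le C_1\log r.$$
* **(W4)** Every path from $x$ to the complement of $B(x,r)$ contains a $\rho(m(r))$-relaxed site.

Say that $(x,r)$ **fails** if there is a time at which $(x,r)$ is light and one of the following holds:

* (W1) is false; or
* $(z,u(r))$ is light for every $z\in B(x,2Mr)$, but (W3) or (W4) is false.

Failure is a union of cylinder events. Let $\mathbf{II}(r)$ be the statement:

> For every $x$ and every $B(x,20Mr)$-walk, $(x,r)$ fails with probability at most $r^{-A}$.

We assume from now on that $H\ge10C_1/\eta$.

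**Lemma 9.** *Let $u$ be large and dyadic. Suppose $(x,u)$ is light at time $t$, and no pair $(z,v)$ with $z\in B(x,6Mu)$ and $v\in[u^{2\beta},u]$ fails. Then $B(x,5Mu)$ is $m$-regular at time $t$ for every $m\in[u,u^{1.8}]$.*

*Proof.* Apply (W1) at $(x,u)$, and then repeatedly at a fixed centre $z$. This shows that $(z,v)$ is light for all $z\in B(x,6Mu)$ and all dyadic $v\in[u^{2\beta},\theta u]$. Put $s_0=u^{3\beta}$. It follows that (W3) and (W4) hold at $(z,v)$ whenever $z\in B(x,(5M+2)u)$ and $v\in[s_0,\theta u]$.

Given such a $z$ and $s\in[s_0,u^{0.99}]$, apply (W3) with a dyadic $v$ satisfying $s\le v^{1-\eta}<2s$. Then $v^{1-2\eta}\le s^{1-\eta}$ and $v^{1-3\eta}\le s^{1-2\eta}$. So, after omitting at most $J$ balls of radius $s^{1-2\eta}$ centred in $B(z,2s)$,
$$\sum_{y\in R_t\cap B(z,s)}\frac1{|y-z|^2+s^{2-2\eta}}\le2C_1\log s. \tag{11}$$

In particular, $R_t\cap B(z,s)$ has at most $4C_1s^2\log s$ points outside the omitted balls. Apply the same bound inside each omitted ball, and continue until the radii drop below $s_0$. This takes a bounded number of generations and moves centres by at most $4s$. Therefore
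$$|R_t\cap B(z,s)|\le C(s^2\log s+s_0^d)\qquad\text{for }z\in B(x,(5M+1)u),\ \ 2\le s\le u^{0.99}.$$

Use this estimate for the omitted balls in (11). For $z\in B(x,(5M+\frac12)u)$ and $s\in[s_0^d,u^{0.99}]$ we get
$$\sum_{\substack{y\in R_t\\ s^{1-\eta}<|y-z|\le s}}|y-z|^{-2}\le4C_1\log s+Cs^{-2\eta}\log s\le5C_1\log s. \tag{12}$$

Now take a path from $z\in B(x,5Mu)$ to the complement of $B(z,m^\gamma)$. Let $v$ be the largest dyadic number not exceeding $u^{\gamma/2}$, and put $\rho_1=\rho(m(v))$. Then $s_0^d=u^{\gamma/4}\le\rho_1\le\rho(m)^{1/2}$ and $\rho(m)\le u^{0.99}$. By (W4) at $(z,v)$, the path contains a $\rho_1$-relaxed site $z'\in B(z,v+1)$.

Sum (12) at $z'$ over those radii $s=\rho(m)^{(1-\eta)^i}$, $i\ge0$, that are at least $\rho_1$. This gives
$$\sum_{y\in R_t\cap B(z',\rho(m))}(1+|y-z'|)^{-2}\le H\log\rho_1+\frac{5C_1}\eta\log\rho(m)\le H\log\rho(m).$$
So $z'$ is $\rho(m)$-relaxed. ∎

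**Proposition 10.** *There is $r_0=r_0(d)$ such that the following holds for dyadic $r\ge r_0$. Assume $\mathbf I(m(r))$, and assume one of the following:*

1. *every site is $m(r)$-regular whatever the range is;*
2. *$\mathbf{II}(v)$ holds for all dyadic $v\in[r^\beta,r/8]$.*

*Then $\mathbf{II}(r)$ holds.*

*Proof.* Fix a $B(x,20Mr)$-walk. Put $m=m(r)$ and $\rho=\rho(m)$, and let $G_t$ be as in Lemma 7.

*Step 1: (P), (W1) and (W2).* In case 1, (P) always holds with $F_u=\emptyset$.

In case 2, consider the pairs $(z,v)$ with $z\in B(x,10Mr)$ and $v\in[r^\beta,r/8]$. There are at most $r^{d+1}$ of them, and their *domains* $B(z,20Mv)$ lie in $B(x,20Mr)$. By Lemma 2, the probability that $J+1$ of them with disjoint domains all fail is at most
$$(r^{d+1-\beta A})^{J+1}\le r^{-2A}.$$
Exclude this event.

For each $u$, take a maximal family of failing pairs with $v\le u$ and disjoint domains. Let $F_u$ be its set of centres, so that $|F_u|\le J$. By maximality, every failing pair with $v\le u$ has its centre within $40Mu$ of $F_u$. Hence Lemma 9 applies to each light pair $(z,v)$ occurring in (P), because $v^{2\beta}\ge r^\beta$ and $m\in[v,v^{1.8}]$. So $(\ell_t,G_t)$ satisfies (P) at all times.

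In both cases, Lemma 7 and Proposition 8 now apply. Outside a further event of probability $Ce^{-\log^2r}$, (W1) and (W2) hold whenever $(x,r)$ is light.

*Step 2: (W4).* Put $u=u(r)$. Consider a time at which $(x,r)$ and all $(z,u)$ with $z\in B(x,2Mr)$ are light. By (P),
$$\text{every site of }B(x,2Mr)\text{ at distance at least }50Mu\text{ from }F_u\text{ is $m$-regular.} \tag{13}$$
Since $JMu=o(r)$, a path from $x$ to the complement of $B(x,r)$ contains such a site $z\in B(x,r/2)$. The rest of the path leaves $B(z,m^\gamma)$, so it contains a $\rho$-relaxed site. This is (W4).

*Step 3: (W3).* We first build a barrier for each possible position of the defects. Put $s_i=r^{1-i\eta}$ and $\delta=r/(3J+3)$. Fix a set $F$ of at most $J$ sites in $B(x,10Mr)$. Fix also $q\in3\delta\mathbb Z\cap[r,(M+1)r]$ such that no $z\in F$ has $q<|z-x|<q+3\delta$.

Let $\chi$ be a smooth cutoff equal to $1$ on $B(x,q+\delta)$ and to $0$ outside $B(x,q+2\delta)$, with $0\le\chi\le1$ and $|\nabla^i\chi|\le Cr^{-i}$ for $i\le3$. Define
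$$D(y)=(|y-x|^2+s_2^2)^{1/2},\qquad \phi=\frac{s_1}{D},\qquad g(y)=1+\chi(y)\Big(\phi(y)+\sum_{z\in F\cap B(x,q)}\frac{s_3}{|y-z|}\Big),$$
$$h=\min(g,2r^\eta),\qquad S=\{y\in B(x,q+\tfrac52\delta):g(y)<2r^\eta\}.$$
For a small constant $c_1>0$, define also
$$\Gamma=\{y\in B(x,s_1):\operatorname{dist}(y,F)>s_3\},\qquad \Sigma=\{q\le|y-x|\le q+3\delta\},$$
$$V=c_1D^{-2}1_\Gamma-r^{-2-\eta/2}1_\Sigma.$$

We check the hypotheses of Lemma 6. Clearly $|V|\le r^{-1.98}$. On $\Gamma$ we have $g\le1+r^\eta+J$, so $\Gamma\subset S$ and $V\le0$ off $S$. At a site off $S$, the function $h$ is either maximal or locally constant.

Let $y\in S$. The bound $g(y)<2r^\eta$ and the choice of $q$ give
$$\operatorname{dist}(y,F)\ge\tfrac12r^{1-4\eta}=\tfrac12r^{0.992}. \tag{14}$$
Hence $|\nabla^ig|\le Cr^{-0.992i}g(y)$ on $B(y,2\rho)$, which gives the first part of (5).

For the second part, note that for $d\ge4$ each function $|y-z|^{-1}$ is superharmonic, and
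$$\Delta\phi=-s_1\big((d-3)|y-x|^2+ds_2^2\big)D^{-5}\le-\phi D^{-2}.$$
There are three cases.

* Suppose $|y-x|\le q+\delta$ and $B(y,\rho)$ misses $\Gamma$. Then $V\le0$ on that ball, and $\Delta g/g\le-\phi/(gD^2)\le-cr^{-2-2\eta}$ at $y$.
* Suppose $B(y,\rho)$ meets $\Gamma$. Then $\phi(y)\ge\frac12$ and $g(y)\le C\phi(y)$, so $\Delta g/g\le-cD^{-2}$ at $y$. On the ball, $V\le2c_1D(y)^{-2}$.
* Suppose $|y-x|>q+\delta$. Then $\Delta g/g\le Cr^{-2-\eta}$ at $y$, and $V=-r^{-2-\eta/2}$ on $B(y,\rho)$.

In each case (5) holds if $c_1$ is small and $r$ is large.

There are at most $r^{2dJ}$ choices of $(F,q)$. Apply Lemma 6 to all of them with $\lambda=(2dJ+2A)\log r$. Outside an event of probability $r^{-2A}$, for every choice and at every time at which $S^+$ is $m$-regular,
$$c_1\sum_{y\in\Gamma}\ell_t(y)D(y)^{-2}\le C\log r+r^{-2-\eta/2}\ell_t(\Sigma). \tag{15}$$

At a time as in Step 2, take $F=F_u$. Divide the shell given by (W2) into $J+1$ shells of width $3\delta$. The interior of one of them misses $F$; take that one as $\Sigma$. By (13) and (14), $S^+$ is $m$-regular. By (W2), the last term of (15) is at most $1$. So (15) gives (W3), with a constant $C_1$ determined by this barrier alone.

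The excluded events have total probability at most $2r^{-2A}+Ce^{-\log^2r}\le r^{-A}$. ∎

## 7. Closing the induction

We choose the remaining constants in the following order.

1. Take a dyadic $n_0\ge r_0^{2/\beta}$, large enough for the arguments below.
2. Take $H\ge10C_1/\eta$ so large that, for all dyadic $m\le n_0$, every site is $\rho(m)$-relaxed whatever the range is.
3. Take $K\ge(n_0+1)^{d-1}$, and at least as large as the constant $C$ in (19) below.
4. Take $a_0$ with $a_0KH\le c_0$. Require also that, for $a\le a_0$ and dyadic $n\le n_0$, (I2) holds and $n^{-1/2}\|X_n\|_2\in[0.9,1.1]$.

The last choice is possible because the law of the first $n_0$ steps tends to that of simple random walk as $a\to0$, uniformly in the weights. With these choices, $\mathbf I(n)$ holds for all dyadic $n\le n_0$.

**Proposition 11.** *$\mathbf I(n)$ holds for every dyadic $n$.*

*Proof.* Let $n>n_0$, and assume $\mathbf I(n')$ for all dyadic $n'<n$. Let $u$ be the largest dyadic number not exceeding $n^{0.6}$.

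For $r\le u$ we have $m(r)\le n^{0.96}<n$. So Proposition 10 and induction on $r$ give $\mathbf{II}(r)$ for all dyadic $r\in[r_0,u]$. Case 1 of that proposition applies when $r^\beta<r_0$, and case 2 applies otherwise.

Let $\mathcal E(y,L)$ be the event that some $(z,v)$ with $z\in B(y,6ML)$ and $v\in[L^{2\beta},L]$ fails. Fix a large dyadic $L_0=L_0(d)$ with $L_0^{2\beta}\ge r_0$. For dyadic $L\in[L_0,u]$, a union bound gives
$$\mathbb P(\mathcal E(y,L))\le CL^{d+1-2\beta A}\le CL^{-118d}\qquad\text{for every }B(y,26ML)\text{-walk}. \tag{16}$$

**Proof of (I4).** At time $\lfloor n^{1.1}\rfloor$ the total local time is less than $u^2$, so every $(y,u)$ is light. Also $n\in[u,u^{1.8}]$. By Lemma 9 and (16), the ball $B(0,2n^{1.1})$ is $n$-regular except with probability $Cn^{1.1d}u^{-118d}\le n^{-p}$. Sites outside this ball are farther than $\rho(n)$ from the range, so they are regular too.

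**Proof of (I1).** Put $\alpha_n=n^{-1/2}\|X_n\|_2$. Corollary 4 with two blocks gives
$$|\alpha_{n'}-\alpha_{n'/2}|\le C(n')^{-0.4}\qquad\text{for dyadic }n_0<n'\le n. \tag{17}$$
Summing gives $|\alpha_n-\alpha_{n_0}|\le Cn_0^{-0.4}\le0.1$.

**Proof of (I2).** Let $Z$ be a concatenation of $k$ independent fresh walks of length $m=n/k$. Apply the Doob and Marcinkiewicz–Zygmund inequalities to the block endpoints, and bound the largest displacement within a block by $k^{1/p}\|X_m^*\|_p$. This gives $\|Z_n^*\|_p\le C_3\sqrt k\,\|X_m^*\|_p$, where $C_3$ depends only on $d$.

Fix a dyadic $k$ with $k^{0.01}\ge2C_3$. By Corollary 4,
$$\|X_n^*\|_p\le\tfrac12C_2n^{0.51}+Ckn^{0.1}\le C_2n^{0.51}.$$
In particular, (3) holds for $n$.

**Proof of (I3).** We may assume $|y|\le n$. Let $\Omega=\{X_n^*\le n^{0.55}\}$. By (3),
$$\mathbb E[\ell_n(y);\Omega^c]\le(n+1)n^{-d}\le C(1+|y|)^{2-d}.$$
It remains to bound $\mathbb E[\ell_n(y);\Omega]$ when $|y|\le n^{0.55}$.

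Let $L_*$ be the largest dyadic $L\in(L_0,u]$ for which $\mathcal E(y,L)$ occurs. Put $L_*=L_0$ if there is none. For dyadic $L\in[L_0,u]$, let $\zeta_L$ be the first time $t$ at which one of the following holds:

* $|X_t|>n^{0.55}$; or
* for some $z$ with $2L\le|z-y|\le2n^{0.55}$, the ball $B(z,|z-y|)$ is not $m(|z-y|)$-regular.

*On $\Omega\cap\{L_*=L\}$ we have $\zeta_L>n$.* To see this, take such a $z$, and a dyadic $L'$ with $L'\le|z-y|<2L'$. Then $L_*<L'\le\theta u$. At time $n$ the pair $(y,u)$ is light, and no $(y,v)$ with $L'\le v\le u$ fails. Iterating (W1) shows that $(y,L')$ is light. Since $\mathcal E(y,L')$ does not occur, Lemma 9 gives the required regularity.

*A hitting estimate.* Put $b=26ML$. We claim that, given any past ending at a site $z$,
$$\mathbb P\big(\text{the walk goes on to hit }B(y,b)\text{ before }\zeta_L\big)\le C\Big(\frac L{1+|z-y|}\Big)^{d-2}. \tag{18}$$
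This is trivial if $|z-y|\le2b$. Otherwise use
$$g(z)=|z-y|^{2-d}-|z-y|^{1.99-d}.$$
At distance $r\ge b$ from $y$, this function is comparable to $r^{2-d}$ and satisfies $\Delta g/g\le-cr^{-2.01}$. So $(g,0)$ is admissible there at scale $r$.

Run successive blocks, each at the scale $r$ given by the current distance to $y$, until a block ends in $B(y,2b)$. Before $\zeta_L$ we have $r\le2n^{0.55}$, and so $m(r)<n$. By Lemma 5, $g(X_t)1\{t<\zeta_L\}$ is a supermartingale along the block endpoints. A block started outside $B(y,2b)$ cannot reach $B(y,b)$. So the event in (18) requires a block to end in $B(y,2b)\setminus B(y,b)$ before $\zeta_L$. There $g\ge cL^{2-d}$, and (18) follows.

*Counting visits.* Let $T$ be the first hitting time of $B(y,b)$. Let $N_L$ be the number of visits to $y$ before $\zeta_L$. By (18) there is a constant $Q\ge2$ such that, from outside $B(y,Qb)$, the walk returns to $B(y,b)$ before $\zeta_L$ with probability at most $\frac12$.

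Consider the successive sojourns that begin on hitting $B(y,b)$ and end on leaving $B(y,Qb)$. Given the past up to $T$, the $i$-th sojourn begins before $\zeta_L$ with probability at most $2^{1-i}$. Given its beginning, its duration has $L^2$ norm at most $CL^{4d}$ by Lemma 1. So, given the past up to $T$, the $L^2$ norm of $N_L$ is at most $CL^{4d}$.

All steps before $T$ are taken from outside $B(y,b)$. So the walk conditioned on its past up to $T$ is still a $B(y,b)$-walk, and (16) applies to it. By (18) and the conditional Cauchy–Schwarz inequality, for $L>L_0$,
$$\mathbb E[\ell_n(y);\Omega,L_*=L]\le\mathbb E[N_L;\mathcal E(y,L)]\le C\Big(\frac L{1+|y|}\Big)^{d-2}L^{4d}L^{-59d}.$$
For $L=L_0$ we use $\mathbb EN_{L_0}\le C(1+|y|)^{2-d}$. Summing over $L$ gives
$$\mathbb E\ell_n(y)\le C(1+|y|)^{2-d}. \tag{19}$$
Here $C$ depends only on $d$, and not on $H$, $K$ or $a$. By the choice of $K$, (I3) holds. ∎

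**Proof of the Theorem.** Part 1 follows from (I3) by monotone convergence.

For part 2, (17) and (I1) show that $\sigma_m$ converges along dyadic $m$ to some $\sigma>0$. Fix a time horizon $t_0\ge1$. For a large integer $n$, let $m$ be the largest dyadic number not exceeding $n^{0.95}$, and let $k=\lceil t_0n/m\rceil$. Then $km\le m^{1.1}$.

Corollary 4 couples $X$, up to time $km$, with a concatenation of $k$ independent blocks. The uniform error is $O(n^{0.15})$ in $L^p$. The block increments are i.i.d. and centred, with covariance $m\sigma_m^2\mathrm{Id}$. By (I2),
$$k\,\mathbb E\big(X_m^*/\sqrt n\big)^p=O\big(n^{0.05-0.0155p}\big)\longrightarrow0.$$
This is Lyapunov's condition for the block increments. It also shows that displacements within blocks are negligible on the scale $\sqrt n$. The invariance principle for triangular arrays of independent variables now gives convergence to $\sigma$ times Brownian motion.

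The same estimates show that $X_n$ is within $o(\sqrt n)$ in $L^2$ of the sum of the first $\lfloor n/m\rfloor$ block increments. Hence $\mathbb E|X_n|^2/n\to d\sigma^2$. ∎
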